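\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\free}{\mathbf{1}_{\mathrm{free}}}

\begin{document}
\title{Quasi-regular tours and constant-factor policies\\ for the dynamic traveling repairman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{titlepage}
\maketitle
We study the \emph{dynamic traveling repairman problem}. Requests arrive at the sites of a metric space according to Poisson processes. A single vehicle must travel to each request and spend a random time serving it. The goal is to minimize the mean waiting time. The problem was posed by Bertsimas and van Ryzin in 1991, and the known guarantees concern Euclidean regions in the limits of light and heavy traffic.

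We give a policy whose guarantee holds in every metric space, for all arrival rates, and at every load. For each $\eps>0$, it is computed in polynomial time, and a vehicle that follows it at speed $1+\eps$ has a mean waiting time within a constant factor $C(\eps)$ of the best possible at speed $1$. Only travel is accelerated; the service times are unchanged.

The policy is built on the method by which Kempe, Schulman and Tamuz construct quasi-regular sequences: round visit frequencies to powers of two, and halve recursively. We apply it to weighted families of tours. Such a family can be rerouted, at a constant factor in length, so that it can be halved again and again. Each halving divides the visits to every site exactly, and the total travel almost exactly.

The additional speed is needed only for requests that are far from all other waiting requests. We show that it can be dropped if the arrival rates form a doubling measure, or if the optimal queue length is at least the number of sites. We do not know whether it can always be dropped.
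\end{titlepage}

\section{Introduction}

The \emph{dynamic traveling repairman problem} of Bertsimas and van Ryzin~\cite{BvR91} is the standard model for routing a vehicle whose work is never finished. Requests keep arriving, and the quality of a route is measured by how long they wait. The survey~\cite{BFPSS} describes the large literature built on it. Typical settings are:
\begin{enumerate}
\item A technician, ambulance or robot that responds to calls in a region or road network.
\item A machine that serves several queues, where the time to switch depends on the queue it leaves and the queue it enters.
\end{enumerate}

More formally, there are $n$ sites in a metric space. Requests arrive at site $x$ as a Poisson process of rate $\nu_x$, and their service times are i.i.d. The \emph{load} $\rho<1$ is the fraction of time that the vehicle must spend on service, so a fraction $1-\rho$ is left for travel. A policy directs the vehicle on the basis of the entire past. We write $W^*$ for the infimum of the mean waiting time over all policies for a vehicle of speed $1$.

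The problem is well understood at its two extremes. In light traffic, the vehicle should wait at the median of the demand. For a fixed density in the plane and $\rho\to1$, policies based on traveling salesman tours are within a constant factor of optimal~\cite{BvR91,BvR93}. These results say nothing about a given instance at a given load, and the second one relies on Euclidean geometry. We are concerned with the question they leave open: is there an efficient policy that is within a constant factor of optimal on \emph{all} instances?

Our starting point is an idea of Kempe, Schulman and Tamuz~\cite{KST}, developed for a security game. A random arrival is likely to fall into a long gap between visits, so visits should be evenly spaced. Exactly even spacing is usually impossible. They observed that \emph{quasi-regular} spacing is enough, and that it can be obtained by rounding the frequencies to powers of two and repeatedly splitting the instance into two equal halves.

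In their game, all targets are at the same distance from each other. In a general metric space, a rarely visited site may be cheap only because it lies on one of many routes between frequently visited sites. What must be split in half is then a family of tours, and it must be split evenly at all sites at once. Theorem~\ref{thm:tours} shows that this is possible after the tours are rerouted, at a constant factor in length.

\subsection{Our Main Result}

\begin{theorem}\label{thm:main}
For every $\eps>0$, there are a constant $C(\eps)$ and a polynomial-time algorithm with the following property. Given any instance, the algorithm outputs a policy for a vehicle of speed $1+\eps$ whose mean waiting time is at most $C(\eps)\cdot W^*$.
\end{theorem}

The constant does not depend on the metric, the number of sites, the rates, the service time distribution or the load. The policy is randomized. Each of its decisions takes time polynomial in the input size and the number of waiting requests.

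The proof separates travel into two kinds. The first kind connects a set of \emph{centers}, about as many as there are waiting requests under an optimal policy. Here, losing a constant factor is harmless, because we can make the tours less frequent. The second kind leads from the centers to the individual requests, and it cannot be reduced in this way. For example, take $n$ sites with equal rates at pairwise distance $1$. Nearly every request costs one unit of travel unless $\Omega(n)$ requests are waiting. We must therefore match the optimum on the second kind of travel up to a factor $1+\eps$. Although the metric traveling salesman problem admits no such approximation unless $\mathrm{P}=\mathrm{NP}$, we show in Section~\ref{sec:matching} that a matching computation suffices once requests wait a constant factor longer.

\subsection{Unit-Speed Policies}

When the second kind of travel can be made small, no additional speed is needed. Let $\lambda=\sum_x\nu_x$, so that $N^*=\lambda W^*$ is the optimal mean number of waiting requests. Call the rates \emph{$\kappa$-doubling} if doubling the radius of a ball around a site multiplies its total rate by at most $\kappa$. An example is a square grid of any size whose rates are within a constant factor of each other.

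\begin{theorem}\label{thm:unit}
For a vehicle of speed $1$, one can compute in polynomial time a policy whose mean number of waiting requests is
\begin{enumerate}
\item $O(N^*+n)$ on every instance, and
\item at most $C(\kappa)\cdot N^*$ if the rates are $\kappa$-doubling.
\end{enumerate}
\end{theorem}

\subsubsection*{Related Work}

The closest earlier results are those of Bertsimas and van Ryzin~\cite{BvR91,BvR93} described above. Their light-traffic policy is the stochastic queue median of Berman, Larson and Chiu~\cite{BLC}, which we use as well. Papastavrou~\cite{Pap} and Pavone, Frazzoli and Bullo~\cite{PFB} gave policies that perform well in both limits. To our knowledge, no earlier policy has a constant-factor guarantee on all instances, even with a constant factor of additional speed.

On finitely many sites, the problem is that of controlling a \emph{polling system}. Boxma, Levy and Weststrate~\cite{BLW} derived visit frequencies for such systems from approximations of the waiting time. Hu, Dong and Perry~\cite{HDP} obtained asymptotically optimal policies for large switching times when the order of visits is given.

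Visiting the points of a metric space at prescribed frequencies has been studied in deterministic models, under the names of persistent monitoring~\cite{AFS}, bamboo garden trimming~\cite{BGT} and replenishment with fixed turnover times~\cite{RFTT}. These papers lose logarithmic factors. Bosman and Olver~\cite{BO} lose a doubly logarithmic factor for inventory routing. In online service with delay~\cite{AGGP}, requests are adversarial, and moving costs money but no time. None of these models involves queueing.

Besides the method of~\cite{KST}, whose power-of-two case goes back to Holte et al.~\cite{Holte}, we use several known ideas. Friggstad and Swamy~\cite{FS} turned fractional paths into an acyclic flow by ordering vertices by their distance from a root; we do so locally, around many roots. The halving step is an Euler partition~\cite{Gabow}. The centers are chosen by the facility location method of Mettu and Plaxton~\cite{MP}, analyzed as in~\cite{BCIS}. Our lower bounds adapt the median and nearest-neighbor bounds of~\cite{BvR91} and the work decomposition of~\cite{BG}. One of them is the analogue of a constraint used for dynamic matching by Aouad and Sar\i ta\c{c}~\cite{AS}. Comparison with a slightly slower optimum is due to Kalyanasundaram and Pruhs~\cite{KP}.

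\section{Preliminaries}

The set $V$ of $n$ sites lies in a geodesic metric space with distance $d$. (Any finite metric becomes one if we join each pair of points by an edge.) The arrival processes are independent, with rates $\nu_x>0$. Service times are independent of them, with mean $b>0$ and finite second moment $b_2$. We write $\rho=\lambda b<1$ and $\gamma=1-\rho$. The input consists of $d$, $\nu$, $b$ and $b_2$, all rational.

The vehicle may stop or turn anywhere. It stays at a site during a service, and services are not interrupted. A policy may be randomized and may use the entire past. As in~\cite{BvR91}, it knows neither future arrivals nor the durations of services that have not begun. The system starts empty. Let $Q(t)$ be the number of requests that have arrived by time $t$ and whose service has not begun. The \emph{cost} of a policy is
\[
\limsup_{H\to\infty}\frac1H\int_0^H\E[Q(t)]\,dt,
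\]
and its mean waiting time is the cost divided by $\lambda$.

The \emph{hub} $o$ is a site minimizing $\sum_x\nu_xd(o,x)$, and $|x|=d(o,x)$. Balls $B(x,r)$ are closed, and sums $\sum_{x,y}$ run over ordered pairs. A \emph{walk} is a finite sequence of sites, its \emph{stops}; two consecutive stops form a \emph{step}. A \emph{trip} is a walk from $o$ to $o$. If $T$ is a power of two (with any integer exponent), the \emph{windows} of length $T$ are the intervals $[jT,(j+1)T)$.

We take $\eps=1/k$ for an integer $k\ge3$, and prove Theorem~\ref{thm:main} for speed $1+O(\eps)$. Constants in $O(\cdot)$ are absolute, and constants in $O_\eps(\cdot)$ depend only on $\eps$.

We use the following standard facts.
\begin{itemize}
\item \emph{The Pollaczek--Khinchine formula.} Let $A$ be a compound Poisson process with non-negative jumps, where $A(1)$ has mean $a$ and variance $v$. Then $\E\sup_{u\ge0}(A(u)-(a+\eta)u)=v/(2\eta)$ for $\eta>0$.
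\item \emph{Kingman's bound}~\cite{Kingman}. If a random walk from $0$ has i.i.d.\ steps with mean $-\eta<0$ and variance $v$, its expected maximum is at most $v/(2\eta)$.
\item \emph{The Mecke formula}~\cite{LP}. The expectation of a sum over the points (or tuples of distinct points) of a Poisson process is obtained by adding the points to the process and integrating them against the intensity.
\item \emph{Packing arborescences}~\cite{BFJ,PS}. Suppose that a digraph has rational arc weights, and that in-weight equals out-weight at each vertex. One can find in polynomial time a weighted family of arborescences rooted at $o$, not necessarily spanning, that uses each arc at most to its weight. Each vertex $u\ne o$ is covered with weight equal to the minimum $o$--$u$ cut.
\end{itemize}

\section{Arbitrary Policies, and Lower Bounds}\label{sec:lower}

In this section, we extract static objects from an arbitrary policy. Given a number $N>0$, let
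\[
W=N/\lambda,\qquad \varphi=\gamma/N,\qquad \omega(x)=1+|x|/W,\qquad \tilde d(x,y)=d(x,y)\,(\omega(x)+\omega(y)).
\]
The weight $\omega$ accounts for the fact that travel far from the hub delays everyone else.

\begin{definition}\label{def:adm}
The number $N$ is \emph{admissible} if $N\ge\lambda^2b_2/(2\gamma)$, $\sum_x\nu_x|x|\le2N$, and one of two conditions holds. Either $N<1/50$ and $\sum_x\nu_x|x|^2=O(W)$, or $N\ge1/50$ and the following objects exist.
\begin{enumerate}
\item \emph{Links:} non-negative numbers $z_{xy}=z_{yx}$ and $m_x$ with
\begin{equation}\label{eq:links}
\sum_yz_{xy}=\nu_x,\quad \sum_{x,y}z_{xy}d(x,y)\le\gamma,\quad z_{xy}\le\frac{m_x\nu_y+m_y\nu_x}2,\quad \sum_xm_x\le N+1 .
\end{equation}
\item \emph{Centers:} a set $C\ni o$ of $O(N)$ sites such that $\delta(x):=d(x,C)$ satisfies
\begin{equation}\label{eq:centers}
\sum_x\nu_x\,\omega(x)\,\delta(x)=O(\gamma).
\end{equation}
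We write $c(x)$ for a center nearest to $x$, and $V_u=c^{-1}(u)$.
\item \emph{Tours:} numbers $f_u>0$ for $u\in C\setminus\{o\}$ with $\sum_u\nu(V_u)/f_u=O(N)$, and a weighted family of trips on $C$. The trips through $u$ have total weight at least $f_u$, and the weighted sum of the $\tilde d$-lengths is $O(\gamma)$.
\end{enumerate}
The implied constants are the absolute constants produced by the proof below.
\end{definition}

\begin{theorem}\label{thm:lower}
Every $N>N^*$ is admissible, and the corresponding objects can be computed in polynomial time.
\end{theorem}

Fix a unit-speed policy of cost less than $N$. There are arbitrarily large horizons $H$ with $\E Q(H)\le N$. We take all rates and time averages $\avg{g}=\lim\frac1H\E\int_0^Hg$ along a sequence of such horizons, chosen so that the finitely many limits below exist. Along it, services begin at $x$ at rate $\nu_x$. Hence the vehicle is \emph{free} (not serving) a fraction $\gamma$ of the time.

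Let $z'_{xy}$ be the rate at which a service at $x$ is directly followed by one at $y$, and let $z_{xy}=(z'_{xy}+z'_{yx})/2$. Call a request \emph{alive} from its arrival until the start of the service that follows its own. Let $m_x$ be the average number of alive requests at $x$.

\begin{lemma}\label{lem:links}
These numbers satisfy \eqref{eq:links}, and $N\ge\lambda^2b_2/(2\gamma)$.
\end{lemma}
\begin{proof}
Only the third part of \eqref{eq:links} needs an argument. Of two consecutively served requests, the one that arrives later does so while the other is alive. Pairs consisting of an alive request at $x$ and a new arrival at $y$ occur at rate $m_x\nu_y$, because the policy does not anticipate arrivals.

The unfinished service time is always at least the workload of the $M/G/1$ queue without travel, whose average is $\lambda b_2/(2\gamma)$. On average, the waiting requests contribute at most $bN$ to it, and the request in service at most $\lambda b_2/2$. Rearranging gives the second claim.
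\end{proof}

\begin{lemma}\label{lem:far}
We have $\sum_x\nu_x|x|\le2N$ and $\sum_{x,y}z_{xy}\tilde d(x,y)=O(\gamma)$.
\end{lemma}
\begin{proof}
Let $\xi(t)$ be the position of the vehicle, $\xi'(t)$ a site nearest to it, and $Y(t)=\min(|\xi(t)|,\max_x|x|)$. A request arriving at $x$ at time $t$ waits at least $d(\xi(t),x)$. This is at least $d(\xi'(t),x)/2$, so the choice of $o$ gives $\sum_x\nu_x|x|\le2N$. It is also at least $Y(t)-|x|$, so $\avg Y\le3W$.

Consider the time between consecutive services at $x$ and $y$, and let $h=\max(|x|,|y|)\ge d(x,y)/2$. During the first or the last $d(x,y)/4$ units of this time, $Y\ge h/2$. Thus $\sum_{x,y}z_{xy}d(x,y)\max(|x|,|y|)\le8\avg{Y\free}$, and it suffices to show that
\begin{equation}\label{eq:free}
\avg{Y\free}=O(\gamma W).
\end{equation}
If $\rho\le1/2$, this follows from $\avg Y\le3W$. So assume that $\rho>1/2$. Then $N\ge1/(8\gamma)$ by Lemma~\ref{lem:links}.

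Let $\bar Q=\min(Q,\lambda\max_x|x|)$. For each $j$, the number of arrivals that find $Q=j$ and the number of service starts that leave $Q=j$ differ by at most one, and they are equal for $j\ge Q(H)$. Arrivals see time averages, so the average of $\bar Q$ just after a service start is $\avg{\bar Q}$. The duration of that service is independent of the past, and $\bar Q$ does not decrease during it. The service periods therefore contribute at least $\rho\avg{\bar Q}$ to $\avg{\bar Q}$. It follows that $\avg{\bar Q\free}\le\gamma N$.

For $j\ge0$, let $y_j=2^{j+3}W$. The sites with $|x|\le y_j/2$ have total rate at least $\lambda/2$. Let $\mathcal E_j(t)$ be the event that they receive fewer than $\lambda y_j/8$ requests during $(t-y_j/2,t]$. For $t\ge y_j$, its probability is at most $\exp(-2^jN/4)$ by the Chernoff bound. If $Y(t)\ge y_j$, then all these requests are still waiting at time $t$. Hence
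\[
Y\le8W+16\,\bar Q/\lambda+\sum_j2y_j\mathbf 1_{\mathcal E_j},
\]
where the sum is over the $j$ with $y_j\le\max_x|x|$. Consequently, $\avg{Y\free}\le24\gamma W+16W\sum_j2^j\exp(-2^jN/4)$. The last sum is $O(1/N)=O(\gamma)$, which proves \eqref{eq:free}.
\end{proof}

\begin{lemma}\label{lem:cut}
For non-empty $A\subseteq V$, let $g(A)=\nu(A)/(16\,m(A)+4)$. If $A\subseteq S$ and $A'\subseteq V\setminus S$ are non-empty, then
$\sum_{x\in S,\,y\notin S}z_{xy}\ge\min(g(A),g(A'))$.
\end{lemma}
\begin{proof}
Call the left-hand side $F$. By symmetry, assume that at least half of the time, the most recently started service is not in $S$. This time consists of maximal intervals, which begin at rate $F$. Let $j=\lfloor4m(A)\rfloor+1$. In each interval, the expected time before the $j$-th arrival in $A$ is at most $j/\nu(A)$. For the rest of the interval, at least $j$ requests are waiting in $A$, which happens at most a quarter of the time. Thus $Fj/\nu(A)\ge1/4$.
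\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The case $N<1/50$ is treated in Appendix~\ref{app:light}, and running times in Appendix~\ref{app:comp}. Assume that $N\ge1/50$, so that $N+1=O(N)$. Lemma~\ref{lem:links} provides the links.

\emph{Centers.} Let $\tilde\nu_x=\omega(x)\nu_x$, and
\[
\alpha(x)=\min\bigl(|x|,\ \min\{r: r\cdot\tilde\nu(B(x,r))\ge\varphi\}\bigr).
\]
The function $\alpha$ is $1$-Lipschitz, and $\alpha(x)\cdot\tilde\nu(\{y:d(x,y)<\alpha(x)\})\le\varphi$. We claim that
\begin{equation}\label{eq:alpha}
\sum_x\tilde\nu_x\alpha(x)=\sum_{x,y}z_{xy}\,\omega(x)\alpha(x)=O(\gamma).
\end{equation}
The pairs with $d(x,y)\ge\alpha(x)/3$ contribute $O(\gamma)$ by Lemma~\ref{lem:far}. Every other pair has $\alpha(x)\le\frac32\alpha(y)$, $\omega(x)\le\frac32\omega(y)$ and $d(x,y)<\min(\alpha(x),\alpha(y))$. By \eqref{eq:links}, it contributes at most $\frac34(m_x\alpha(x)\tilde\nu_y+m_y\alpha(y)\tilde\nu_x)$. These terms add up to at most $\frac32\varphi(N+1)=O(\gamma)$.

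Start from $C=\{o\}$. Scan the sites by non-decreasing $\alpha$, and add $x$ to $C$ if $d(x,C)>2\alpha(x)$. Then $\delta\le2\alpha$, which gives \eqref{eq:centers}. Each added center $u$ has $\alpha(u)<|u|$, and so $\alpha(u)\tilde\nu(B(u,\alpha(u)))\ge\varphi$. These balls are disjoint. A site $y$ in the ball of $u$ has $\alpha(y)>\alpha(u)/2$; otherwise it would have been scanned earlier, and $u$ would not have been added. Therefore, $(|C|-1)\varphi\le2\sum_x\tilde\nu_x\alpha(x)$, and $|C|=O(N)$.

\emph{Tours.} Let $\bar z_{uv}=\sum_{x\in V_u,\,y\in V_v}z_{xy}$. We have $\omega(c(x))\le2\omega(x)$ and $\delta(x)\le\delta(y)+d(x,y)$. Hence
\[
\tilde d(c(x),c(y))=O\bigl(\tilde d(x,y)+\omega(x)\delta(x)+\omega(y)\delta(y)\bigr),
\]
and $\sum_{u,v}\bar z_{uv}\tilde d(u,v)=O(\gamma)$. Let $g_u=g(V_u)$, so that $\sum_u\nu(V_u)/g_u=O(N)$. By Lemma~\ref{lem:cut}, every cut of $\bar z$ that separates $u$ from $v$ has weight at least $\min(g_u,g_v)$.

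By Markov's inequality, there is a $W'=\Theta(W)$ such that the centers with $g_u\ge1/W'$, which we call \emph{busy}, satisfy $\sum\nu(V_u)\ge2\lambda/3$. Fix a busy center $w$. Summing over the cuts given by balls around $w$ shows that every busy center is within distance $O(\gamma W)$ of $w$. The difference $d(w,x)-|x|$ is at most $2d(w,x)-|w|$, and also at most $|w|$. Using the first bound when $c(x)$ is busy and the second one otherwise, the choice of $o$ gives
\[
0\le\sum_x\nu_x(d(w,x)-|x|)\le O(\lambda\gamma W)+2\sum_x\nu_x\delta(x)-\lambda|w|/3 .
\]
Since $1/\lambda=O(W)$, we get $|w|=O(\gamma W)$. Add $1/W'$ to $\bar z_{ow}$ and $\bar z_{wo}$; this adds $O(\gamma)$ to the $\tilde d$-length. Every cut separating $u$ from $o$ now has weight at least $f_u:=\min(g_u,1/W')$, and $\sum_u\nu(V_u)/f_u=O(N)$. To obtain the trips, pack arborescences in $\bar z$ and walk around each of them.
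\end{proof}

\section{Quasi-Regular Tours}\label{sec:tours}

In this section, we turn a weighted family of trips into a quasi-regular sequence of trips. The sequence will also carry additional work, which is revealed over time. A \emph{loop} is a closed walk, and its first stop is its \emph{anchor}.

\begin{theorem}\label{thm:tours}
Let $C'\subseteq V\setminus\{o\}$ be a set of centers, and let $L\le T_u\le P$ for $u\in C'$ be powers of two. Suppose that a weighted family of trips on $C'\cup\{o\}$ has total length $\Lambda$, and covers each $u$ with weight at least $1/T_u$. At the start of each window $J$ with $L\le|J|\le P$, we receive loops of total length $X_J$. Each is anchored at $o$, or at a center with $T_u\le|J|$. All centers and all stops of loops lie in $B(o,R)$.

Then we can output one trip at the start of each window $I$ of length $L$, such that:
\begin{enumerate}
\item Each $u$ is visited by a trip in every window of length $T_u$.
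\item Each stop of a loop received for $J$ is visited by a trip in $J$.
\item The trip for $I$ has length at most $O(\Lambda L+R)+\sum_{J\supseteq I}X_J\cdot L/|J|$.
\end{enumerate}
\end{theorem}

The coefficient of the last sum is exactly $1$, which is essential for Theorem~\ref{thm:main}.

An Euler partition divides the steps of a family of trips into two halves with equal degrees. The halves, however, may contain cycles that are not connected to the hub. We first reroute the trips so that this cannot happen. Order the centers by non-decreasing $T_u$, with $o$ first. We will make each center a \emph{guest} of an earlier one, its \emph{host}, and order the guests of each host in a \emph{list}. A \emph{route} of $v$ starts at $v$, visits some of the guests of $v$ in list order, and returns to $v$.

\begin{lemma}\label{lem:hosts}
One can compute hosts, lists and a multiset of routes with total length $O(\Lambda P)$, such that each $u\in C'$ is a guest on exactly $P/T_u$ routes, and has exactly $24P/T_u$ routes of its own.
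\end{lemma}
\begin{proof}
Write $p_u=1/T_u$. Once the lists are fixed, the shortest such multiset is a minimum-cost flow with integer data. It therefore suffices to give weighted routes of total length $O(\Lambda)$, with weights $p_u$ and $24p_u$ in place of the two counts.

View the complete graph on $C'\cup\{o\}$ as a continuous space, and each trip as a curve parametrized by length. Give each parameter interval the Lebesgue measure times the weight of the trip, so that the total measure is $\Lambda$. By splitting trips into copies, select for each $u$ trips through $u$ of total weight exactly $p_u$.

Let $\sigma_u$ be the distance from $u$ to the nearest earlier center. On each trip selected for $u$, fix a visit to $u$. For $t\le\sigma_u$, let $\pi(t)$ be the first parameter from this visit on at which the trip is at distance $t$ from $u$. We call $\pi$ a \emph{ray} of $u$. The distance from $u$ has slope $\pm1$ along the trip, so $\pi$ preserves Lebesgue measure.

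\emph{Painting.} We process the centers in order, and paint parameters of the trips. The candidate radii for $u$ are $2^{-j}\sigma_u/12$ for $0\le j\le1+\lceil\log_2n\rceil$. Let $r_u$ be the largest candidate $r$ for which the paint located in $B(u,3r)$ has measure at most $p_ur/2$. We erase all paint in $B(u,3r_u)$, and paint $\pi([0,r_u])$ with color $u$ for every ray $\pi$ of $u$. If no candidate qualifies, then $r_u$ is the smallest candidate, and $u$ neither erases nor paints.

A center that paints increases the painted measure by at least $p_ur_u/2$. A center that does not has $p_ur_u\le p_u\sigma_u/n\le\Lambda/n$. Therefore,
\begin{equation}\label{eq:radii}
\sum_up_ur_u\le3\Lambda .
\end{equation}

\emph{Choosing hosts.} If $r_u=\sigma_u/12$, the host of $u$ is the nearest earlier center $v$. If $v=o$, we use the route $o,u,o$ with weight $p_u$. Otherwise, we set $t_u=0$, and attach $u$ to rays of $v$ of total weight $p_u/24$. This is possible because $p_v\ge p_u$.

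Now suppose that $r_u<\sigma_u/12$. Just before $u$ is processed, the paint in $B(u,6r_u)$ has measure more than $p_ur_u/2$. We claim that it has only one color. Suppose that it has the colors $v$ and $w$, with $v$ earlier. Color $w$ lies in $B(w,r_w)$, and color $v$ lies outside $B(w,3r_w)$, so $2r_w<12r_u$. Then $d(u,w)\le6r_u+r_w<12r_u\le\sigma_u$, a contradiction.

The single color $v$ is the host of $u$. A point $\pi(t)$ on a ray of $v$ can lie in $B(u,6r_u)$ only if $|t-d(u,v)|\le6r_u$. By averaging, there is a $t_u$ such that the rays for which $\pi(t_u)$ still has color $v$ and lies in $B(u,6r_u)$ weigh at least $p_u/24$. We attach $u$ at $\pi(t_u)$ to a weight of exactly $p_u/24$ of these rays, splitting rays if necessary.

Each list is sorted by $t_u$. Each ray of $v$ defines a route through the guests attached to it. Multiplying the weights of these routes by $24$ gives the required weights.

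\emph{The length of the routes.} Rays of different centers may overlap, so we cannot simply add their lengths. Fix a trip $\Gamma$. For each center $v$ that paints $\Gamma$, let $I_v=[\pi(0),\pi(r_v)]$. The curve $\Gamma(I_v)$ lies in $B(v,r_v)$. Insert these intervals in order, and let the \emph{owner} of a parameter be the last center so far whose interval contains it. We maintain a curve $\Gamma_v$ for each $v$, initially $\Gamma(I_v)$. When $I_w$ is inserted, divide it into maximal pieces with the same previous owner. Replace each piece, in the curve of that owner, by a shortest path between its ends. This path has length at most $2r_w$.

The number of pieces is one more than the number of changes of owner inside $I_w$. Each such change is at an endpoint of an earlier interval $I_v$, and $r_v\ge d(v,w)-r_w\ge r_w$. The change disappears when $I_w$ is inserted, so each endpoint is counted at most once. The shortest paths thus have total length at most $6\sum_vr_v$. The parts that are never replaced are disjoint. Hence the curves $\Gamma_v$ have total length at most that of $\Gamma$ plus $6\sum_vr_v$.

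We claim that a guest $u$ attached to the ray of $v$ on $\Gamma$ is within distance $12r_u$ of $\Gamma_v$, at points that follow the list order. This is clear if the point of attachment is never replaced, which includes the case $t_u=0$. Otherwise, the point lies in a piece replaced by some $w$. It still had color $v$ when $u$ was processed, so $w$ is not earlier than $u$. If $w\ne u$, then $12r_w\le d(u,w)\le6r_u+r_w$. In both cases $r_w\le r_u$, so the start of the piece is within distance $8r_u$ of $u$.

A route of $v$ is therefore no longer than $\Gamma_v$, plus $r_v$ for the return, plus $24r_u$ for each guest $u$. (If $v$ does not paint, take $\Gamma_v$ to be the point $v$.) Summing with weights and using \eqref{eq:radii} gives total length $O(\Lambda)$.
\end{proof}

Next, we describe the objects that are halved. Each center $u\in C'$ has two \emph{terminals}, both located at $u$. The terminal $u$ represents it as a guest, and the terminal $\hat u$ represents it as a host. We extend the list of each host $v$ by putting $\hat v$ at both ends, where $\hat o=o$.

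A \emph{bundle} for a window $J$ is a multiset of walks, called \emph{segments}, with the following properties.
\begin{itemize}
\item Each segment starts and ends at $o$ or at a terminal of a center with $T_u\le|J|$.
\item For each such center, exactly $|J|/T_u$ segments start at $u$, and as many end there. The same holds for $\hat u$ with $24|J|/T_u$.
\item Each segment starts at $o$, ends at $o$, or leads from an entry of a list to a later entry of that list.
\end{itemize}

\begin{lemma}\label{lem:halve}
Consider a bundle for $J$ of length $\ell$, with all stops in $B(o,R)$. It can be divided into bundles for the two halves of $J$, each of length at most $\ell/2+5R$, which together contain all of its stops. If $|J|=L$, it can be joined into one trip of length $\ell$.
\end{lemma}
\begin{proof}
First, we remove the terminals of the centers with $T_u=|J|$, from the latest center to the earliest. When we reach $u$, its guests have no terminals left. So every segment at $\hat u$ is closed or has its other end at $o$. Join the segments from $o$ to $\hat u$ in pairs with those from $\hat u$ to $o$. Then join the single segment ending at $u$, the closed segments at $\hat u$, and the single segment starting at $u$. This preserves the third property. If $|J|=L$, only trips remain, which proves the second claim.

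All remaining counts at terminals are even. At each terminal other than $o$, pair up the segments that start there, and separately those that end there. The pairs form a graph of maximum degree two on the segments. Along a cycle, the two kinds of pairs alternate, so the graph is bipartite. Any proper two-coloring gives two bundles for the halves of $J$.

It remains to balance their lengths. To \emph{cut} a segment at a stop $x$ is to replace it with its part up to $x$ followed by a step to $o$, and a step from $o$ followed by its part from $x$ on. This adds at most $2R$ to the length, preserves the three properties, and breaks the graph at that segment.

Start from any proper coloring, and swap the colors in one component after another. In the end, the difference between the two lengths has been negated, so its sign changes at some component. Stop just before this component. If it is a cycle, cut it once to make it a path. Now swap the colors of its original steps one at a time, in their order along the path. A step has length at most $2R$, so at some moment the original steps of the two colors differ in length by at most $2R$. Cut at the stop reached at this moment. The coloring is again proper, and each color has length at most $\ell/2+R+4R$.
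\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tours}]
The steps of the routes in Lemma~\ref{lem:hosts} form a bundle of length $O(\Lambda P)$. We use it for every window of length $P$. At the start of a window $J$, we splice each new loop into a segment that starts at its anchor. A loop anchored at $o$ becomes a segment of its own. Then we apply Lemma~\ref{lem:halve}. The first two claims hold because no stop is lost. The third one follows by induction over the windows, since $5R(1+\frac12+\frac14+\cdots)=10R$.
\end{proof}

\section{Routing via Matching}\label{sec:matching}

In this section, we show how to serve a batch of requests by short loops. Fix links and centers as in Definition~\ref{def:adm}. Serving a request at $x$ from its center takes length $2\delta(x)$. Moving directly from $x$ to $y$, when this is shorter than the two connections to centers, saves
\[
s(x,y)=\bigl(\delta(x)+\delta(y)-d(x,y)\bigr)^+\ \le\ 2\min(\delta(x),\delta(y)).
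\]
By \eqref{eq:links},
\begin{equation}\label{eq:savings}
2\sum_x\nu_x\delta(x)-\sum_{x,y}z_{xy}s(x,y)\le\gamma .
\end{equation}
We show that nearly all of these savings can be realized. Let $D=k^2$ and $M=kD^k$.

\begin{theorem}\label{thm:matching}
Let $G$ be a set of sites, and $e_G=\sum_{x\in G}\nu_x\delta(x)$. Suppose that all $x,y\in G$ satisfy $2^{-k}\Delta<\delta(x)\le\Delta$ and $z_{xy}\le\nu_x\nu_yT/M$. Suppose also that each $x\in G$ has an anchor within distance $\delta(x)/(1-\eps)$.

Then the requests arriving in $G$ during a window of length $T$ can be covered, in polynomial time, by loops through these anchors. The total length is at most a random variable $\hat X$ with
\[
\E\hat X\le T\Bigl((2+O(\eps))\,e_G-\sum_{x,y\in G}z_{xy}s(x,y)\Bigr),\qquad \operatorname{Var}\hat X=O_\eps(\Delta\,e_GT).
\]
Adding one request at any site of $G$ changes $\hat X$ by $O_\eps(\Delta)$ in expected absolute value.
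\end{theorem}

\begin{algorithm}[htb]
\caption{Loops for one batch\label{alg:batch}}
\begin{algorithmic}[1]
\STATE Independently join each two requests, at sites $x,y$ with $s(x,y)>0$, with probability $Dz_{xy}/(\nu_x\nu_yT)$.
\STATE At each request in turn, delete edges until its degree is at most $(1+\eps)D$.
\STATE While there is a cycle with fewer than $k$ edges, delete one of its edges.
\STATE Delete a forest so that all degrees become even, and orient the rest along Euler tours.
\STATE Find vertex-disjoint directed cycles that maximize the sum of $s$ over their edges.
\STATE Connect each cycle to the anchor of its request with the least $\delta$, and back. Connect each remaining request to its own anchor, and back.
\end{algorithmic}
\end{algorithm}

\begin{proof}
We use Algorithm~\ref{alg:batch}. The probabilities in Step~1 are at most $D/M$. The forest in Step~4 is what remains after removing cycles for as long as possible. Step~5 is a bipartite matching problem.

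For a request $i$, write $\delta_i$ for the value of $\delta$ at its site. In the graph of Step~1, let $\deg_i$ be its degree, and $\operatorname{cyc}_i$ the number of cycles through $i$ with fewer than $k$ edges. Given the site of $i$, the degree is Poisson with some mean $D_i\le D$. Moreover, $\E\operatorname{cyc}_i\le\sum_{j<k}D^{j-1}\cdot D/M\le1$.

Step~2 deletes at most $(\deg_i-D_i-\eps D)^+\le(\deg_i-D_i)^2/(4\eps D)$ edges at $i$. The edges of a forest can be assigned to distinct endpoints. An edge at $i$ has $s\le2\delta_i$. So the sum of $s$ over the surviving edges is at least
\[
\Sigma=\sum_{\text{edges of Step 1}}s\ -\ \sum_i2\delta_i\Bigl(\frac{(\deg_i-D_i)^2}{4\eps D}+\operatorname{cyc}_i+1\Bigr).
\]
Sending $2/((1+\eps)D)$ units along each surviving arc gives a circulation with at most one unit through each request. By the integrality of circulations, the cycles of Step~5 save at least $2\Sigma/((1+\eps)D)$.

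The length of a cycle is the sum of $2\delta_i$ over its requests, minus its savings. It has at least $k$ requests, so connecting it to an anchor costs at most $3\eps$ times the sum of their $\delta_i$. A remaining request costs at most $(2+3\eps)\delta_i$. The total length is thus at most
\[
\hat X=(2+3\eps)\sum_i\delta_i-\frac{2\Sigma}{(1+\eps)D}.
\]
By the Mecke formula, $\E\sum_i\delta_i=e_GT$, and
\[
\E\Sigma\ge\frac{TD}2\sum_{x,y\in G}z_{xy}s(x,y)-2e_GT\Bigl(\frac1{4\eps}+2\Bigr).
\]
Since $D=\eps^{-2}$ and $\sum_{x,y\in G}z_{xy}s(x,y)\le2e_G$, the bound on the mean follows.

Expanding the square writes $\hat X$ as a sum over the vertices, edges, two-edge paths and short cycles of the random graph. Each term is $O_\eps(\Delta)$ and depends only on the sites involved. By the Mecke formula, vertex-disjoint pairs of these subgraphs contribute exactly $(\E\hat X)^2$ to $\E\hat X^2$. The union of any other pair is connected and has fewer than $2k$ vertices. Counting along a spanning tree, the expected number of such pairs is $O_\eps(\nu(G)T)$. Hence the variance is $O_\eps(\Delta^2\nu(G)T)=O_\eps(\Delta e_GT)$. In the same way, an added request lies in $O_\eps(1)$ of the subgraphs in expectation.
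\end{proof}

\section{A Constant-Factor Policy}\label{sec:policy}

In this section, we combine the two constructions. Fix an admissible $N\ge1/50$, with its links, centers and tours. Algorithm~\ref{alg:policy} gives the outline of the policy, and its parameters are defined below.

\begin{algorithm}[htb]
\caption{The policy\label{alg:policy}}
\begin{algorithmic}[1]
\STATE Divide the sites into zones by their distance from $o$. Declare each site $x$ \emph{direct}, \emph{single} or \emph{linked}, and give it a batching time $\tau(x)$.
\STATE When a request arrives at a direct site $x$, release the trip $o,x,o$ to serve it.
\STATE Collect all other requests at $x$ over windows of length $\tau(x)$. At the end of a window, give each single request its own loop, and cover the linked ones using Algorithm~\ref{alg:batch}.
\STATE In each zone, run the algorithm of Theorem~\ref{thm:tours}. Pass it these loops for the next window of length $\tau(x)$, and release the trips it outputs.
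\STATE Execute all released trips in the order of their release. Wait at $o$ if there is none.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:policy}
At speed $1+O(\eps)$, the policy has cost $O_\eps(N)$.
\end{theorem}

\subsection{Zones, Periods and Batches}

For $\theta\in\{0,\ldots,k-1\}$ and $a\in\mathbb Z$, let $R_a=2^{\theta+ka}$. A site $x$ is in \emph{zone} $a$ if $|x|\in(R_{a-1},R_a]$, and in \emph{band} $j$ if $\delta(x)\in(R_{j-1},R_j]$. We ignore empty zones.

For uniformly random $\theta$, two numbers $0<p\le q$ fall into different intervals with probability at most $\eps(1+\log_2(q/p))\le\eps(1+2(q-p)/p)$. If $p,q$ are the values of $|\cdot|$, or of $\delta$, at $x$ and $y$, then $s(x,y)\le2p$ and $q-p\le d(x,y)$. So $s(x,y)$ times this probability is at most $\eps(s(x,y)+4d(x,y))$. We can therefore fix a $\theta$ for which
\begin{equation}\label{eq:shift}
\sum_{x,y\text{ in different zones or bands}}z_{xy}s(x,y)=O(\eps\gamma).
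\end{equation}

Zone $a$ uses the centers $C_a=\{u\in C:\eps R_{a-1}<|u|\le2R_a\}$. The \emph{anchor} of a site $x$ in the zone is $c(x)$ if $c(x)\in C_a$, and $o$ otherwise. In the second case $|c(x)|\le\eps|x|$. So the distance to the anchor is always at most $\min(|x|,\delta(x)/(1-\eps))$. Let $e_a$ be the sum of $\nu_x\delta(x)$ over the zone, and $\omega_a=1+R_a/W$.

\begin{lemma}\label{lem:zones}
There are powers of two $T_u=O_\eps(1/f_u)$ and $L_a$, and for each zone a weighted family of trips on $C_a\cup\{o\}$ of total length $\Lambda_a$, such that the following hold. The family covers each $u\in C_a$ with weight at least $1/T_u$, we have $L_a\le T_u$ for $u\in C_a$, and
\begin{equation}\label{eq:slots}
(\Lambda_a+\eps e_a)L_a\le R_a,\qquad\sum_a\frac{R_a}{L_a}=O(\eps\gamma),\qquad\sum_a\frac{R_a^2}{L_a}=O_\eps(\gamma W).
\end{equation}
\end{lemma}
\begin{proof}
Let $h_a(x)$ be the distance from the number $|x|$ to the complement of $(\eps R_{a-1}/2,3R_a)$. As $h_a$ is $1$-Lipschitz, $d_a(x,y)=\min(d(x,y),h_a(x)+h_a(y))$ satisfies the triangle inequality. On $C_a\cup\{o\}$, we have $|u|=O_\eps(h_a(u))$, and hence $d=O_\eps(d_a)$. Each $x$ has $h_a(x)>0$ for only $O_\eps(1)$ zones, all with $\omega_a=O_\eps(\omega(x))$. Thus $\sum_a\omega_ad_a=O_\eps(\tilde d)$.

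Shortcut the trips of Definition~\ref{def:adm} to $C_a\cup\{o\}$, and divide their weights by a constant $K_0$. Let $T_u$ be $K_0/f_u$, rounded up to a power of two. By the preceding paragraph, $\sum_a\omega_a\Lambda_a=O_\eps(\gamma/K_0)$. Each $u\in C_a$ has $|u|/T_u\le\Lambda_a$, so $\Lambda'_a:=\Lambda_a+\max_{u\in C_a}R_a/T_u$ is $O_\eps(\Lambda_a)$. (An empty maximum is $0$.) Choose $K_0=O_\eps(1)$ so that $\sum_a\omega_a\Lambda'_a\le\eps\gamma$.

Let $L_a$ be the largest power of two with $(\Lambda'_a+\eps e_a)L_a\le R_a$. It exists because a zone with $e_a=0$ contains a center. Then $R_a/L_a<2(\Lambda'_a+\eps e_a)$, and \eqref{eq:slots} follows from \eqref{eq:centers} and $R_a\le\omega_aW$.
\end{proof}

Call a site \emph{near} if $|x|\le\eps\gamma/\lambda$, and \emph{far} if $|x|>W/\eps$. The hub is \emph{direct}, and so is every near or far site whose anchor is $o$. For any other site $x$, in zone $a$, let $T(x)=T_{c(x)}$ if its anchor is $c(x)\in C_a$, and $T(x)=L_a$ otherwise. Then
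\begin{equation}\label{eq:periods}
\sum_{x\text{ not direct}}\nu_xT(x)=O_\eps(N).
\end{equation}
Indeed, the sites of the first kind contribute $O_\eps(\sum_u\nu(V_u)/f_u)$. Those of the second kind have $\delta(x)\ge R_{a-1}/2$, so by \eqref{eq:slots} they contribute $O_\eps(1)$ per zone. They are neither near nor far. The ratio between these two thresholds is $N/(\eps^2\gamma)$, and $1/\gamma\le\max(2,8N)$. So they occupy $O_\eps(N)$ zones.

A site that is neither direct nor far is \emph{linked} if $\max(T(x),m_x/\nu_x)\le K\delta(x)/\varphi$, for a constant $K=O_\eps(1)$. All remaining sites are \emph{single}. By \eqref{eq:links} and \eqref{eq:periods}, we can choose $K$ so that the sites failing this inequality have $\sum\nu_x\delta(x)\le\eps\gamma$. Near sites contribute at most $\eps\gamma$ to this sum, and far sites $O(\eps\gamma)$ by \eqref{eq:centers}. Hence
\begin{equation}\label{eq:unlinked}
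\sum_{x\text{ not linked}}\nu_x\delta(x)=O(\eps\gamma).
\end{equation}

Let $\tau(x)=0$ for direct sites, and $\tau(x)=T(x)$ for single sites. The linked sites in zone $a$ and band $j$ form a \emph{group} $G$, with $\Delta=R_j\le R_a$. Their common batching time is $MK\Delta/\varphi$, rounded up to a power of two. By \eqref{eq:links}, each group satisfies the assumptions of Theorem~\ref{thm:matching}, and we run Algorithm~\ref{alg:batch} on each group separately. By \eqref{eq:centers} and \eqref{eq:periods},
\begin{equation}\label{eq:batching}
\sum_x\nu_x\tau(x)=O_\eps(N).
\end{equation}
Let $\bar e_G$ be the mean of $\hat X$ for the group $G$, divided by its batching time. Since $s(x,y)\le2\min(\delta(x),\delta(y))$, the pairs that do not lie in one group have $\sum z_{xy}s(x,y)=O(\eps\gamma)$, by \eqref{eq:shift} and \eqref{eq:unlinked}. Theorem~\ref{thm:matching} and \eqref{eq:savings} now give
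\begin{equation}\label{eq:linked}
\sum_G(\bar e_G+\eps e_G)\le(1+O(\eps))\gamma .
\end{equation}

Finally, $\tau(x)\ge T(x)\ge L_a$ for all sites of zone $a$ that are not direct. So Theorem~\ref{thm:tours} applies to the zone, with $L=L_a$, $R=2R_a$, and $P$ the largest of all the periods above. Call the windows of length $L_a$ the \emph{slots} of the zone. Imagine the length of each loop spread uniformly over the window for which it is passed on. By \eqref{eq:slots}, the trip of a slot has length at most $c_1R_a$ plus the loop length spread over that slot, for an absolute constant $c_1$.

\subsection{The Queue of Trips}

\begin{proof}[Proof of Theorem~\ref{thm:policy}]
Let $U(t)$ be the time needed to finish all trips released by time $t$. It is the supremum, over $u\ge0$, of the duration of the trips released in $[t-u,t]$, minus $u$. We divide this duration into service and three kinds of travel, and allot a rate to each part. The \emph{excess} of a part is the supremum over $u$ of its amount in $[t-u,t]$ minus its rate times $u$.

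Service will get the rate $\rho+\eps\gamma$. The rates for travel, measured in length per unit of time, will add up to $(1+O(\eps))\gamma$. At speed $1+O(\eps)$, they fit into the remaining fraction $(1-\eps)\gamma$ of the time. Then $U(t)$ is at most the sum $\hat U(t)$ of the four excesses, or of upper bounds on them. We show that each has mean $O_\eps(W)$, on average over $t$.

\emph{Service.} A request at $x$ is released within time $2\tau(x)$ of its arrival. If it is released in $[t-u,t]$, it therefore arrived in $(t-2\tau(x),t]$ or in $[t-u-2\tau(x),t-2\tau(x)]$. By \eqref{eq:batching}, the requests of the first kind need expected service time $O_\eps(bN)=O_\eps(W)$. Those of the second kind are dominated by a compound Poisson process in $u$ with mean rate $\rho$. Their expected excess is at most $\lambda b_2/(2\eps\gamma)\le W/\eps$.

\emph{Direct requests.} Their travel is a compound Poisson process with jumps $2|x|\le3\delta(x)$. Its mean rate is $O(\eps\gamma)$ by \eqref{eq:unlinked}, and its variance rate is $O(\gamma W)$ by \eqref{eq:centers}. We allot its mean rate plus $\eps\gamma$. The expected excess is $O(W/\eps)$.

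\emph{Linked requests.} Allot the rate $\bar e_G+\eps e_G$ to a group $G$ in zone $a$, with batching time $T$. Replace the length of each batch by its upper bound $\hat X$. The slots starting in $[t-u,t]$ lie in $[t-u,t+L_a]$. The length spread over $[t,t+L_a]$ has mean $O(e_GL_a)$, which adds up to $O(R_a/\eps)$ over the groups of the zone.

The excess of the length spread over $[t-u,t]$ is at most the sum of two terms. One is $(\hat X-(\bar e_G+\eps e_G)T)^+$ for the batch whose length is being spread at time $t$. The other is the maximum of the random walk formed by the same differences for the earlier batches. By Kingman's bound, each has mean at most $\operatorname{Var}\hat X/(2\eps e_GT)=O_\eps(\Delta)$. Linked sites are not far, so their zones have $R_a=O_\eps(W)$. The total over all groups is thus $O_\eps(\sum_a\sum_{j\le a}R_j)=O_\eps(W)$.

\emph{Single requests and tours.} Suppose that $j$ slots of zone $a$ start in $[t-u,t]$. The remaining travel of the zone is at most $A_a(u)=c_1jR_a+Z$, where $Z$ is the length of the loops of single requests that is spread over these slots. Let $e'_a\le3e_a$ be the rate at which such length arrives, and $q_a=c_1R_a/L_a+2e'_a$. By \eqref{eq:slots} and \eqref{eq:unlinked}, $\sum_aq_a=O(\eps\gamma)$ and $q_aL_a=O_\eps(R_a)$.

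The variable $Z$ is a sum over Poisson points, with terms at most $2R_a$ and mean at most $e'_ajL_a$. Hence $\E\exp(Z/(2R_a))\le\exp(2e'_ajL_a/(2R_a))$. Using $jL_a\le u+L_a$ and $x^+\le2R_a\exp(x/(2R_a))$, we get for all $y\ge0$ that
\begin{equation}\label{eq:tail}
\E\,(A_a(u)-q_au-y)^+\le O_\eps(R_a)\cdot\exp(-y/(2R_a)).
\end{equation}
The left-hand side is $0$ unless $j\ge1$, which holds for at most a fraction $u/L_a$ of the times $t$.

Let $\eta=\eps\gamma$, and allot the rate $2(\eta+\sum_aq_a)=O(\eps\gamma)$ to all zones together. Let $y_a(v)=\frac14\sqrt{R_a\eta v}$ if $R_a\le\eta v$, and $y_a(v)=0$ otherwise. The $R_a$ are distinct powers of two, so $\sum_ay_a(v)\le\eta v$. Rounding $u$ up to a power of two $v$ shows that the excess is at most
\[
\sum_a\sum_v\bigl(A_a(v)-q_av-y_a(v)\bigr)^+ .
\]
By \eqref{eq:tail} and \eqref{eq:slots}, the expectation of this sum is bounded by a periodic function of $t$ whose average is at most
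\[
\sum_a\sum_v\frac v{L_a}\,O_\eps(R_a)\exp\Bigl(-\frac{y_a(v)}{2R_a}\Bigr)=O_\eps\Bigl(\sum_a\frac{R_a^2}{\eta L_a}\Bigr)=O_\eps(W).
\]
Together with \eqref{eq:linked}, the rates for travel add up to $(1+O(\eps))\gamma$, as promised.

\emph{Waiting times.} A request arriving at $x$ at time $t$ waits at most $2\tau(x)+\hat U(t+2\tau(x))$. By the Mecke formula, we must evaluate $\hat U$ with this request added to the arrivals. This increases the expected excess of service by at most $b=\rho W/N=O(W)$. It increases that of travel by at most $2|x|$ if $x$ is direct or single. If $x$ is linked, the increase is $O_\eps(\Delta)=O_\eps(W)$ by Theorem~\ref{thm:matching}. The cost of the policy is therefore at most
\[
\sum_x\nu_x\bigl(2\tau(x)+2|x|+O_\eps(W)\bigr)=O_\eps(N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $N=\lambda^2b_2/\gamma$, which is at most $2N^*$ by Lemma~\ref{lem:links}. Double $N$ until the algorithm of Theorem~\ref{thm:lower} certifies that it is admissible. At that point, $N\le2N^*$. If $N\ge1/50$, use Theorem~\ref{thm:policy}. Otherwise, use the policy of Appendix~\ref{app:light}.
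\end{proof}

\subsection{Removing the Additional Speed}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Suppose that the centers also satisfy $\sum_x\nu_x\delta(x)=O(\eps\gamma)$. Then the left-hand side of \eqref{eq:linked} is $O(\eps\gamma)$, and so is the total rate for travel. Fix $\eps$ to be an absolute constant small enough that this rate is at most $(1-\eps)\gamma$. The proof of Theorem~\ref{thm:policy} then applies at speed $1$. For the first claim, it now suffices to try only values $N\ge n$, and to take $C=V$.

For the second claim, define $\alpha'\le\alpha$ as in the proof of Theorem~\ref{thm:lower}, with $\varphi/K_1$ in place of $\varphi$. Here $K_1$ is a large constant depending on $\kappa$ and $\eps$. Choose the centers using $\alpha'$. By \eqref{eq:alpha}, the bound \eqref{eq:centers} holds with the same constant, and $|C|=O(K_1N)$. The constants in the third part of Definition~\ref{def:adm} now depend on $K_1$. This affects $K_0$, $K$ and the final cost, but not the bounds on the rates.

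It remains to show that $\sum_x\nu_x\alpha'(x)=O(\eps\gamma)$. Near sites, far sites and sites with $\alpha'(x)\le\eps\alpha(x)$ contribute $O(\eps\gamma)$. Any other site has $\eps\alpha(x)\,\nu(B(x,\eps\alpha(x)))<\varphi/K_1$. By the doubling property,
\[
\alpha(x)\,\nu(B(x,2\alpha(x)))\le K_2\varphi/K_1,
\]
where $K_2$ depends only on $\kappa$ and $\eps$. If $\alpha(x)<|x|$, then $\alpha(x)\,\nu(B(x,\alpha(x)))\ge\varphi/(1+2/\eps)$, which is impossible for large $K_1$. So $\alpha(x)=|x|$, and $|x|\,\nu(B(o,|x|))\le K_2\varphi/K_1$. Apply this to the farthest such site in a ring $2^{i-1}<|x|\le2^i$. It shows that the ring contributes at most $K_2\varphi/K_1$. There are $O_\eps(N)$ rings between the near and the far sites, so the total is at most $\eps\gamma$ for large $K_1$.
\end{proof}

\section{Future Work}

The main remaining question is whether Theorem~\ref{thm:main} holds at speed $1$ for all instances. A related question is the dependence of $C(\eps)$ on $\eps$. Our bound is more than exponential in $1/\eps$, because of the width of the zones and the removal of short cycles. We have not tried to optimize any constants.

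We assumed a finite set of sites with known rates. Since the approximation factor does not depend on the number of sites, it is natural to ask for a policy that only samples from a continuous distribution, or that learns the rates as it goes.

Two generalizations appear to need new ideas. With several vehicles, the light-traffic limit contains the $k$-median problem, and there is no single hub. With priorities among the requests, executing trips in order of release is no longer adequate, because one trip may carry both urgent and unimportant work.

\appendix

\section{Light Traffic}\label{app:light}

Let $N^*<N<1/50$. We complete the proof of Theorem~\ref{thm:lower} by showing that $\sum_x\nu_x|x|^2=O(W)$. For $t\ge4W$, the set $S_t=\{x:|x|>t\}$ has rate at most $\lambda/2$. Since $m(V)\le2$, Lemma~\ref{lem:cut} gives $\nu(S_t)\le36\sum_{x\in S_t,\,y\notin S_t}z_{xy}$. Multiplying by $2t$ and integrating over $t\ge4W$,
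\[
\sum_x\nu_x|x|^2\le16\lambda W^2+36\sum_{x,y}z_{xy}\bigl(|x|^2-|y|^2\bigr)^+\le16NW+36W\sum_{x,y}z_{xy}\tilde d(x,y)=O(W).
\]

For any admissible $N<1/50$, we use the policy of~\cite{BLC}: serve the requests in order of arrival, each by its own trip from $o$, at speed $1$. This is an $M/G/1$ queue. Because $\rho^2\le\lambda^2b_2\le2N$, its load is at most $\rho+4N\le0.28$. By the Pollaczek--Khinchine formula, the mean waiting time is
\[
O\Bigl(\lambda b_2+\sum_x\nu_x|x|^2\Bigr)+\frac1\lambda\sum_x\nu_x|x|=O(W).
\]

\section{Computational Considerations}\label{app:comp}

The objects of Definition~\ref{def:adm} can be found without knowing a good policy. The links solve the linear system \eqref{eq:links}. The centers come from the explicit greedy rule, and their two bounds are checked directly. For the tours, we solve for symmetric $\bar z\ge0$ and positive $f$, subject to the cut constraints and the bounds on $\sum\bar z_{uv}\tilde d(u,v)$ and $\sum_u\nu(V_u)/f_u$. We may restrict $f_u$ to a range of polynomially many powers of two, and replace $1/f_u$ by its piecewise linear interpolation at these points, losing a constant factor. The result is a linear program whose separation problem is a minimum cut computation. All these steps succeed when $N>N^*$.

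In Lemma~\ref{lem:hosts}, a ball meets each edge in at most two intervals. So the painted sets are unions of polynomially many intervals, with rational endpoints of polynomial size. The integer flows are stored with multiplicities in binary.

The policy keeps only the bundles for the windows containing the current time, and for their siblings. There are polynomially many of them. In Lemma~\ref{lem:halve}, we first divide identical segments evenly between the two halves, which leaves at most one copy of each. Apart from the inserted loops, each level adds only polynomially many steps to the description of a bundle. Thus each trip is computed in time polynomial in the input size and the number of waiting requests.

\end{document}
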